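\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newcommand{\RNA}{\mathrm{RNA}}
\newcommand{\ed}{\mathrm{ed}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\Row}{\mathrm{Row}}
\newcommand{\Zone}{\mathrm{Zone}}
\newcommand{\eps}{\varepsilon}

\title{Equivalence of RNA Folding and other\\ Context-Free Distance Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
RNA folding, Dyck edit distance and language edit distance are three classical problems with cubic dynamic programs. They share their fastest algorithms and their conditional lower bounds. RNA folding is the most restricted of the three, and it is known to reduce to the other two.

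We prove the converse. For every fixed context-free grammar, computing the edit distance from a string to the language reduces in near-linear time to a constant number of RNA folding instances over $\{A,C,G,U\}$. We also reduce RNA folding over an arbitrary alphabet exactly to four letters, with a logarithmic increase in length. Consequently, the three problems have the same time complexity up to polylogarithmic factors. No hardness hypothesis is used.
\end{abstract}

\section{Introduction}

A molecule that pairs with itself, a document with misplaced tags and a program with syntax errors all pose the same kind of task: find the nested structure that best explains a given string. Dynamic programming over substrings solves such tasks in cubic time. Its instances range from a rule about four nucleotides to error correction for an arbitrary grammar. One might hope that the simplest of them has a special algorithm that does not extend to the rest. We show that it has none, up to polylogarithmic factors.

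\paragraph{RNA folding.}
Given a string over $\{A,C,G,U\}$, find the largest number of non-crossing $A$--$U$ and $C$--$G$ pairs \cite{NJ80}. The problem has no states and no costs, and a pair may occur in either order.

\paragraph{Language edit distance.}
Fix a context-free grammar. Given a string, find the least number of insertions, deletions and substitutions that turn it into a word of the language \cite{AP72}. Testing for distance zero is context-free recognition. For the language of well-bracketed strings the problem is called \emph{Dyck edit distance}.

\paragraph{Previous work.}
Valiant \cite{Val75} solved recognition in matrix multiplication time $n^{\omega+o(1)}$. Bringmann, Grandoni, Saha and Vassilevska Williams \cite{BGSV16} gave the first truly subcubic algorithm for language edit distance, and obtained RNA folding as a special case. The best bound we know for all three problems is $n^{(3+\omega)/2+o(1)}$, due to Chi, Duan, Xie and Zhang \cite{CDXZ22}.

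Abboud, Backurs and Vassilevska Williams \cite{ABV15b} proved $n^{\omega-o(1)}$ lower bounds under the $k$-Clique hypothesis, with separate reductions for recognition, RNA folding and Dyck edit distance. The closest work to ours is that of Chang \cite{Cha19}. He extended the clique reduction to four letters, and he reduced four-letter RNA folding to Dyck edit distance. Hu, Nogler and Saha \cite{HNS25} use the latter reduction to transfer dynamic lower bounds.

To our knowledge, the opposite direction has been open. We know of no earlier tight reduction to RNA folding from language edit distance, from Dyck edit distance, or even from recognition. A common lower bound does not supply one: RNA folding might have had exponent $\omega$ while language edit distance did not. The distinction has become more important now that refutations of several fine-grained hypotheses have been announced (see \cite{Fis26}), since an equivalence survives the failure of any hypothesis.

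\subsection{Our results}

Write $\RNA(X)$ for the largest number of pairs in a folding of $X$. Our main result makes RNA folding a hardest language edit distance problem.

\begin{theorem}\label{thm:main}
For every context-free grammar $G$ with a nonempty language there are constants $k,h$ and a deterministic algorithm with the following property. Given a string $w$ of length $n\ge2$, it outputs in $O(n\log^h n)$ time strings $X_1,\dots,X_k$ over $\{A,C,G,U\}$ and integers $N_1,\dots,N_k$ such that
\[
\ed(w,L(G))=\min_j\bigl(N_j-\RNA(X_j)\bigr).
\]
\end{theorem}

In particular, every context-free language can be recognized by folding RNA strings of near-linear length. One step of the proof is an exact alphabet reduction. Let $\|X\|=|X|-2\RNA(X)$ be the number of positions that an optimal folding leaves unmatched.

\begin{theorem}\label{thm:alphabet}
Given a string $w$ of length $n$ over any number of complementary pairs of letters, one can compute in $O(n\log n)$ time a string $X$ over $\{A,C,G,U\}$ with $\|X\|=2n+\|w\|$.
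\end{theorem}

Together with Chang's reduction, these results give an equivalence.

\begin{theorem}\label{thm:equiv}
Let $c\ge1$. If one of the following problems can be solved in $\tilde O(n^c)$ time, then all of them can:
\begin{enumerate}
\item RNA folding over $\{A,C,G,U\}$;
\item RNA folding over an arbitrary alphabet;
\item Dyck edit distance with five pairs of brackets;
\item Dyck edit distance with arbitrarily many pairs of brackets;
\item language edit distance, for every fixed context-free grammar.
\end{enumerate}
\end{theorem}

We do not determine the common exponent. The theorem says that the gap between $\omega$ and $(3+\omega)/2$ is a single question, and that it suffices to study it for four nucleotides.

\subsection{Technical contribution}

Our starting point is the quadratic hardness proof for LCS by Abboud, Backurs and Vassilevska Williams \cite{ABV15a}. It simulates weights by repeating letters. It then uses heavy letters in a \emph{selection gadget}, in which one string slides along another and padding makes all offsets equally valuable. The same authors carried weights and selection over to folding in \cite{ABV15b}. In those proofs the gadgets select a witness for a hard search problem. We use them to select an entire derivation.

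Letting every position choose a short word of brackets suffices to describe any context-free language. This is the idea of Greibach's hardest language \cite{Gre73}. For edit distance there is a further obstacle. With near-linear total weight, a typical bracket can carry only a small penalty, while one violation of the grammar can save $\Omega(n)$ edits. For example, a concatenation of two palindromes may be far from every palindrome.

Our first contribution is a layout in which every possible violation can be repaired at constant cost. Each strongly connected part of the grammar receives private copies of substrings of the input. Its treatment depends on whether it is linear or branching, a distinction familiar from the computation of downward closures \cite{Cou91}. The copies are joined into a walk that goes back and forth over the input. This walk is a selection gadget with many sliding parts: its backward steps cancel the copies that are not used, and what remains spells the input once.

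Our second contribution is the alphabet reduction. We view $\|X\|$ as the cancellation norm in a free group \cite{BGKM16}, and encode a letter $x$ as a conjugate $\gamma_xt\gamma_x^{-1}$. Deleting a few conjugating letters can rename a letter throughout a long interval, so this encoding alone fails. We arrange that only one letter can be renamed in each interval, and we design gadgets for which this does not help.

\section{Preliminaries}

We work on a word RAM. Letters of large alphabets are integers of $O(\log n)$ bits. The empty string is $\eps$.

\subsection{Formal definitions of the measures}

\begin{definition}[Folding]
Each \emph{generator} $x$ gives a positive letter $x$ and a negative letter $\bar x$, which are \emph{inverses}. A \emph{matching} of a string is a set of disjoint pairs of positions, called \emph{arcs}, with no two arcs $(i,j),(i',j')$ such that $i<i'<j<j'$. It is a \emph{folding} if every arc joins inverse letters, in either order. The maximum number of arcs in a folding of $X$ is $\RNA(X)$.
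\end{definition}

The alphabet $\{A,C,G,U\}$ is the case of two generators. For a set $J$ of positions, $X[J]$ is the corresponding subsequence. Two sets \emph{cross} if there are $i<i'<j<j'$ with $i,j$ in one and $i',j'$ in the other. Taking the union of foldings gives the following.

\begin{fact}\label{fact:sub}
If the positions of $X$ are partitioned into pairwise non-crossing sets $J$, then $\|X\|\le\sum_J\|X[J]\|$.
\end{fact}

\begin{definition}[Language edit distance]
Let $\ed(w,z)$ be the least number of insertions, deletions and substitutions that turn $w$ into $z$. For a language $L$, let $\ed(w,L)=\min_{z\in L}\ed(w,z)$.
\end{definition}

For a fixed grammar we may fix the input alphabet, by identifying all letters that the grammar does not use.

\subsection{Bracket Selection}

Our reductions pass through the following problem.

\begin{definition}[Bracket Selection]
The input is a sequence of \emph{blocks} and a positive integer \emph{penalty} $P$. Each block is a nonempty list of \emph{options}. An option is a word of at most three typed brackets, with a nonnegative integer cost. A solution chooses one option in each block and a matching of their concatenation. Every arc must join an opening bracket to a closing bracket of the same type in a later block. The \emph{value} of the instance is the minimum of
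\[
(\text{total cost of the chosen options})+P\cdot(\text{number of unmatched brackets}).
\]
\end{definition}

The number of bracket types is unrestricted. In our instances, $P$ and the costs are bounded by constants.

\section{Hardness for RNA folding over large alphabets}

In this section we prove Theorem~\ref{thm:main} with an unrestricted number of generators. Section~\ref{sec:four} reduces that number to two.

\subsection{Reducing weighted folding to folding}

Give each generator a positive integer weight $\wt$, shared by its two letters and by the arcs that join them. Let $\|X\|_{\wt}$ be the least total weight of unmatched positions in a folding. The next lemma is from \cite{ABV15b}, where it adapts the LCS lemma of \cite{ABV15a}. We include a short proof.

\begin{lemma}\label{lem:weights}
If $X'$ is obtained from $X$ by repeating each letter as many times as its weight, then $\|X'\|=\|X\|_{\wt}$.
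\end{lemma}

\begin{proof}
An arc of $X$ expands into parallel arcs of $X'$. Conversely, take a folding of $X'$. For positions $i,j$ of $X$, divide the number of arcs between their runs by their common weight. This gives a fractional matching in a bipartite graph, with positive letters on one side and negative letters on the other. No two edges of its support cross. The bipartite matching polytope is integral, so the support contains a folding of $X$ whose weight is at least the number of arcs we started with.
\end{proof}

\subsection{Reducing Bracket Selection to folding}

\begin{lemma}\label{lem:select}
Given a Bracket Selection instance with $m$ options and with bounded costs and penalty, one can compute in $O(m\log^3m)$ time a string $X$ and an integer $N$ such that the value is $N-\RNA(X)$.
\end{lemma}

\begin{proof}
We first remove the direction of the brackets. Name the blocks, in increasing order, by binary strings of one length $O(\log m)$ that all start with $01$. Replace each option by all its \emph{variants}, with the same cost. In a variant, an opening bracket of type $x$ becomes a letter $(x,v)$, where $v0$ is a prefix of the block's name. A closing bracket becomes the inverse of a letter $(x,v)$, where $v1$ is a prefix of the name.

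Inverse letters can now occur only with the opening bracket in an earlier block. Conversely, a legal arc is realized by taking $v$ to be the longest common prefix of the two names. So the value is unchanged if we use foldings of the variants. Each option has $O(\log^3m)$ variants, and no block contains two inverse letters.

Let a block have options $W_1,\dots,W_r$ with costs $c_1,\dots,c_r$, and put $p_j=c_j+P|W_j|$. Its \emph{selection gadget} uses fresh generators $a_i,b_i$:
\[
a_{r-1}\cdots a_1\;W_1\;b_1\bar a_1\;W_2\;b_2\bar a_2\;\cdots\;b_{r-1}\bar a_{r-1}\;W_r\;\bar b_{r-1}\cdots\bar b_1 .
\]
Set $\wt(a_i)=6P+p_i$ and $\wt(b_i)=6P+p_{i+1}$. Letters of the options have weight $2P$. Concatenate the gadgets.

Say that a folding \emph{selects} $j$ if the fresh generators it matches in the gadget are exactly $a_1,\dots,a_{j-1},b_j,\dots,b_{r-1}$. Their arcs have total weight $6P(r-1)+\sum_ip_i-p_j$. They enclose every option except $W_j$, and an enclosed option has no partners. Suppose a folding selects an option in every gadget. Then its remaining arcs can be any folding of the selected words. Its weight is therefore $N$ minus the objective of the corresponding solution, where $N$ is the sum of $6P(r-1)+\sum_ip_i$ over the gadgets.

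It remains to see that some heaviest folding has this form. In one gadget, let $j-1$ be the largest index of a matched $a_i$, with $j=1$ if there is none. Let $j'$ be the smallest index of a matched $b_i$, with $j'=r$ if there is none. The arcs of $a_i$ and $b_{i'}$ cross when $i'\le i$, so $j\le j'$. Only $W_j,\dots,W_{j'}$ can have arcs. Remove the arcs at $W_{j+1},\dots,W_{j'}$, losing at most $6P(j'-j)$. We can then add all missing arcs needed to select $j$, gaining at least as much. Do this in every gadget, and apply Lemma~\ref{lem:weights}.
\end{proof}

\subsection{Reducing language edit distance to Bracket Selection}

\begin{theorem}\label{thm:bs}
Fix a grammar $G$ such that $L=L(G)\setminus\{\eps\}$ is nonempty. Given $w$ of length $n$, one can compute in $n\log^{O(1)}n$ time a constant number of Bracket Selection instances, with bounded costs and penalty, whose least value is $\ed(w,L)$.
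\end{theorem}

The rest of the section proves this theorem. All constants may depend on $G$.

\paragraph{Layered grammars.}
As in \cite{AP72}, we express edits by rules with costs. The cost of a derivation is the sum of the costs of its rules.

A \emph{layered grammar} $\Lambda$ is defined recursively. It has finitely many \emph{nonterminals}, one of which is its start symbol, and finitely many \emph{slots}. Both are called \emph{symbols}. A rule rewrites a nonterminal into one or two symbols at a nonnegative integer cost. Every nonterminal can reach every symbol through these rules, and the start symbol derives some terminal string. Each slot is bound in one of two ways:
\begin{itemize}
\item to a terminal $b$, in which case it derives $b$ at cost $0$ or $\eps$ at cost $1$;
\item to a previously defined layered grammar, whose start symbol it derives at cost $0$.
\end{itemize}
Moreover, $\Lambda$ is of one of two kinds:
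\begin{itemize}
\item \emph{Branching}: some rule has two nonterminals on its right side.
\item \emph{Linear}: every slot is bound to a grammar and occurs exactly once in the rules. One rule, the \emph{exit rule}, has only slots on its right side. These one or two slots are \emph{central}. Every other rule is $A\to XB$ or $A\to BX$, with $B$ a nonterminal and $X$ a \emph{left} or \emph{right} slot, respectively.
\end{itemize}
Let $\cost_\Lambda(y)$ be the least cost of deriving $y$ from the start symbol.

\begin{lemma}\label{lem:layers}
There is a finite family of layered grammars such that $\ed(y,L)=\min_\Lambda\cost_\Lambda(y)$ for all strings $y$.
\end{lemma}

\begin{proof}
For a terminal $a$, take one nonterminal $A$ and a slot $X_b$ for each terminal $b$. The rule $A\to X_b$ costs $0$ if $a=b$ and $1$ otherwise. The rules $A\to X_bA$, $A\to AX_b$ and $A\to AA$ cost $1$. This grammar is branching, and its cost function is $\ed(\cdot,a)$. For the upper bound on the cost, keep one letter of $y$ (an $a$ if there is one) and pay for the others, or use $A\to X_a\to\eps$. The lower bound follows by induction on derivations, using $|y|\le\ed(y,a)+1$.

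Now take a grammar for $L$ in Chomsky normal form without useless symbols. Process its strongly connected components from the bottom up, constructing a family for each nonterminal $A$. Take the rules whose left side is in the component of $A$, at cost $0$. In each rule, replace every terminal and every nonterminal of a lower component by a fresh slot, bound to a member of its family. Include a copy of the rule for every such choice.

If some rule has two nonterminals of the component, the result is a branching grammar, and it alone is the family of $A$. Otherwise every derivation uses exactly one rule that has only slots on its right side. Make one linear grammar for each such rule, dropping the others and their slots. Correctness follows because the distance to a union is the minimum of the distances, and
\[
\ed(y,L_1L_2)=\min_{y=y_1y_2}\bigl(\ed(y_1,L_1)+\ed(y_2,L_2)\bigr).\qedhere
\]
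\end{proof}

Fix a member $\Lambda_0$ of the family. We will construct an instance whose value lies between $\ed(w,L)$ and $\cost_{\Lambda_0}(w)$. This suffices by Lemma~\ref{lem:layers}.

\paragraph{Zones.}
Let $\hat n$ be the least power of two with $\hat n\ge n$. Consider the path on vertices $0,\dots,\hat n$. Edge $i$ joins $i-1$ to $i$, and carries the letter $w_i$ if $i\le n$. The \emph{anchor} of a dyadic interval $[s,e]$ is $\lfloor(s+e)/2\rfloor$. If $p<q$, the smallest dyadic interval containing $[p,q]$ has its anchor in $[p,q-1]$.

We build a sequence of \emph{sites}. A site is either a \emph{joint}, located at a vertex, or a \emph{leaf}, located on an edge. For a set $\mathcal X$ of slots and a dyadic interval $R=[s,e]$, the sequence $\Row(\mathcal X,R)$ lists the following for $x=s,\dots,e$. First comes a joint at $x$. Then, for every $X\in\mathcal X$ and every dyadic $R'\subseteq R$ with anchor $x$:
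\begin{itemize}
\item if $X$ is bound to a grammar $\Lambda'$, a fresh copy of $\Zone(\Lambda',R')$;
\item if $X$ is bound to $b$, $R'=[x,x+1]$, and edge $x+1$ carries $b$, a leaf on that edge.
\end{itemize}
These zones and leaves are \emph{attached} to $X$. For branching $\Lambda$, define $\Zone(\Lambda,R)=\Row(\text{all slots},R)$. For linear $\Lambda$, let the central slots be bound to $\Lambda_1,\Lambda_2$, in that order. Then $\Zone(\Lambda,R)$ is
\[
\Row(\text{left slots},R)\;\Zone(\Lambda_1,R)\;\Row(\emptyset,R)\;\Zone(\Lambda_2,R)\;\Row(\text{right slots},R).
\]
The two displayed zones are attached to the central slots. If there is only one central slot, omit the third and fourth parts.

Our sequence of sites is $\Zone(\Lambda_0,[0,\hat n])$. Its zones are intervals of sites, any two nested or disjoint, and the nesting depth is constant. The \emph{own} sites of a zone are those outside its proper subzones.

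Give each zone $z$ a private copy of the symbols and rules of its layered grammar, with start symbol $S_z$. Write $S$ for the start symbol of the outermost zone. A slot now derives, at cost $0$, any leaf attached to it or the start symbol of any zone attached to it. A slot bound to a terminal can still be erased at cost $1$. We say that a symbol \emph{derives a set $Y$ of leaves} if it derives their list in site order. Forgetting the zones turns a derivation from $S$ into a derivation in $\Lambda_0$ of the same cost.

Since terminals can be erased, there is a constant $D$ such that each of the following costs at most $D$:
\begin{enumerate}
\item[(F1)] deriving $\eps$ from any symbol;
\item[(F2)] deriving, from $S_z$, any single symbol or leaf of $z$ or of its subzones;
\item[(F3)] deriving, from a nonterminal of $z$, any nonterminal of $z$, and, if $z$ is branching, any string of at most three symbols of $z$.
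\end{enumerate}

The purpose of the layout is the next lemma, which lets us insert one derivation into another.

\begin{lemma}[Splicing]\label{lem:splice}
There is a constant $\Delta$ with the following property. Let $z'\subseteq z$ be zones. Let $Y,Y'$ be disjoint sets of leaves, with $Y'$ nonempty and no leaf of $Y$ between two leaves of $Y'$. Suppose that
\begin{itemize}
\item $S_z$ derives $Y$ at cost $c$;
\item some symbol or own leaf of $z'$ derives $Y'$ at cost $c'$;
\item no proper subzone of $z'$ contains leaves of $Y$ on both sides of $Y'$.
\end{itemize}
Then $S_z$ derives $Y\cup Y'$ at cost at most $c+c'+\Delta$.
\end{lemma}

\begin{proof}
We induct on the nesting depth below $z$. Each step adds $O(D)$ and invokes the induction at most twice, so the total is constant. Let $T$ be the derivation of $Y$. An \emph{atom} is a subtree rooted at a slot of $z$. A subtree \emph{straddles} if it has leaves on both sides of $Y'$.

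Suppose that an atom of $T$ straddles. It is derived through a child zone $z''$ of $z$, which therefore contains $Y'$. The zones $z'$ and $z''$ are nested, and the third hypothesis gives $z'\subseteq z''$. Apply the induction to this atom and substitute the result in $T$.

Assume from now on that no atom straddles. By (F2), there is a derivation $T'$ of $Y'$ from $S_z$ of cost at most $c'+D$. If $Y$ is empty, we are done.

\textbf{The branching case.} If $Y'$ precedes or follows all of $Y$, derive $S_zS_z$ from $S_z$ and use $T$ and $T'$ in the appropriate order. Otherwise, the lowest straddling node of $T$ uses a rule $A\to BB'$ of $z$. Replace that rule by a derivation of $BS_zB'$ from $A$, using (F3), and put $T'$ in the middle.

\textbf{The linear case.} A derivation from $S_z$ is a chain of non-exit rules followed by the exit rule. The chain emits the left atoms from left to right and the right atoms from right to left. Cut the chain of $T$ and insert the chain of $T'$ at the cut. The two connections cost at most $D$ each by (F3). Choose the cut as follows.
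\begin{itemize}
\item If $Y'$ lies in the left row, cut after the last nonempty left atom that precedes $Y'$, or at the top if there is none.
\item If $Y'$ lies in the right row, cut after the last emitted nonempty right atom that follows $Y'$, or at the top if there is none.
\item Otherwise, cut at the bottom. In this case all leaves of $Y$ in the left row precede $Y'$, and all those in the right row follow it.
\end{itemize}
The left and right atoms are now emitted in the correct order.

Finally, use the exit rule once. For each central slot, the atoms of $T$ and $T'$ lie in the unique zone attached to it. If the atom of $T'$ is empty, discard it. Otherwise merge the two by induction, taking that zone as both $z$ and $z'$. The third hypothesis holds because the atom of $T$ lies on one side of $Y'$.
\end{proof}

\paragraph{The walk.}
Join the sites into a walk from vertex $0$ to vertex $n$. A joint is a visit to its vertex, and a leaf is a forward step over its edge. Between consecutive sites, and at the two ends, insert the shortest possible sequence of steps.

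A copy of $\Zone(\Lambda',R')$ adds $O(|R'|)$ connecting steps to its row. The dyadic subintervals of $R$ have total length $O(|R|\log(2|R|))$. By induction on the constant depth, there are $n\log^{O(1)}n$ steps and joints.

\paragraph{The instance.}
There is one block for every step and every joint, in order, and one final block. A leaf is a step and has a single block.

Each edge has two \emph{walk bracket} types. One is opened by a forward step over the edge and closed by a backward step. The other is opened by a backward step and closed by a forward step. Every step has its two walk brackets as options of cost $0$. Every joint has an empty option of cost $0$.

Each symbol $U$ has two \emph{tree bracket} types. The pair $[_U\;]_U$ will link a left child to its parent. The pair $\langle_U\;\rangle_U$ will link a parent to its right child. Let $e(U,V)$ be the least cost of deriving the single symbol or leaf $V$ from $U$. For a given $V$, this is finite for only a constant number of symbols $U$, all in zones containing $V$. Its finite values are constants that can be precomputed from $\Lambda_0$. Add the following options for every $U$ that gives a finite cost.
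\begin{itemize}
\item A leaf $\lambda$ gets the options $[_U$ and $\rangle_U$, each of cost $e(U,\lambda)$.
\item For each rule $A\to BB'$ of a zone $z$, of cost $c$, every own joint of $z$ gets the options
\[
]_B\;[_U\;\langle_{B'}\qquad\text{and}\qquad ]_B\;\rangle_U\;\langle_{B'},
\]
each of cost $c+e(U,A)$.
\end{itemize}
We call the bracket indexed by $U$ the \emph{parent bracket}, and the other two the \emph{child brackets}. A site that chooses one of these options is \emph{active}. The final block has the single option $]_S$, of cost $0$. Set $P=2D+2\Delta+1$.

The next two lemmas bound the value from both sides.

\begin{lemma}\label{lem:complete}
The value is at most $\cost_{\Lambda_0}(w)$.
\end{lemma}

\begin{proof}
Take an optimal derivation of $w$. Call a binary node \emph{essential} if both its subtrees have nonempty yields. Its \emph{vertex} is the point at which these yields meet. We place the derivation in the zones, with each input letter at a leaf on its edge and each essential node at a joint on its vertex. The in-order sequence of these letters and nodes will follow the site order.

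Suppose a subderivation has been assigned to a zone whose interval contains its yield. Put each noncentral atom with nonempty yield $[p,q]$ in the zone or leaf attached to its slot for the smallest dyadic interval containing $[p,q]$. That zone or leaf comes after the joint at $p$ and before the joint at $q$ of its row. Put central atoms in the central zones. Empty atoms can use any attached zone, or be erased directly if their slot is bound to a terminal.

In a branching zone, put all essential nodes in the only row. In a linear zone, use the left row for rules $A\to XB$, the right row for rules $A\to BX$, and the middle row for the exit rule. In both cases the required order holds, and we recurse into the atoms.

Activate the sites so obtained. Their options describe the tree that remains after contracting the nonessential chains, with the root choosing $[_S$. The total cost is at most that of the derivation. By induction, the brackets of a subtree match internally, except for its parent bracket, which no internal arc encloses. So all tree brackets are matched, including the final one.

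Between consecutive active sites, the walk starts and ends at the same vertex. The same holds before the first and after the last. A closed walk on a path cancels completely by repeatedly pairing adjacent opposite steps. This matches all walk brackets, and none of their arcs encloses a tree bracket.
\end{proof}

\begin{lemma}\label{lem:sound}
The value is at least $\ed(w,L)$.
\end{lemma}

\begin{proof}
Consider a solution with option cost $c$ and $u$ unmatched brackets. Let $w'$ be the string carried by its active leaves.

\begin{claim}\label{cl:walk}
$\ed(w,w')\le u$.
\end{claim}

\begin{proof}
Call a step \emph{free} if it is not an end of an arc between walk brackets. Such an arc, together with the steps under it, forms a closed walk. Deleting the maximal ones leaves a walk of free steps from $0$ to $n$. Its first crossings of the edges $1,\dots,n$ are forward and occur in order.

Let $b$ be the number of free backward steps. Each arc pairs a forward step with a backward step, so there are $n+b$ free forward steps. Their list of edges is thus obtained from $1,\dots,n$ by $b$ insertions. At most $u-b$ of them are not active leaves. Deleting those gives the list of edges of the active leaves.
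\end{proof}

Link two active sites if an arc joins their tree brackets. Every such arc joins a parent bracket to a child bracket. The \emph{span} of a connected component is the smallest interval of sites containing it.

\begin{claim}\label{cl:forest}
The components are binary trees, possibly with missing children, whose in-order is the site order. There are at most $u+1$ of them. The span of a component contains no site of another component whose span is at least as long.
\end{claim}

\begin{proof}
Let $y$ be the left child of $x$, so that $y$ precedes $x$. The only bracket of $x$ or $y$ under their arc is the right child bracket of $y$, if it has one. Since arcs do not cross, all descendants of $y$ through that bracket lie strictly between $y$ and $x$. Following the chain of left children shows that all left descendants of $x$ precede $x$. Symmetrically, its right descendants follow it. Hence there are no cycles and the order is as claimed.

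The parent bracket of a root is either unmatched or matched to the final block, which bounds the number of components. Finally, suppose a site of $T'$ lies in the span of another component $T$. It lies under an arc of $T$, so all of $T'$ does, and the span of $T'$ is strictly shorter.
\end{proof}

Fill each missing child with a derivation of $\eps$. By (F1), this costs at most $Du$ in total. Each component now gives a derivation of its leaves. It starts from the left side of the rule chosen at its root, or from the root itself if that is a leaf. These derivations have total cost at most $c+Du$.

If $u=0$, there is one component, and it is linked to the final block. Then $S$ derives $w'=w$ at cost $c$, and Lemma~\ref{lem:layers} gives $\ed(w,L)\le c$.

Suppose $u\ge1$. Start with a derivation of $\eps$ from $S$. Insert the components that have leaves in order of decreasing span length, using Lemma~\ref{lem:splice}. Take $z$ to be the outermost zone, and $z'$ the zone that owns the root of the component being inserted. By Claim~\ref{cl:forest}, its span contains no previously inserted leaf. A zone with previous leaves on both sides therefore contains the entire span, including the root, and cannot be a proper subzone of $z'$. So the lemma applies.

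We obtain a derivation of $w'$ of cost at most $c+Du+D+\Delta(u+1)$. By Lemma~\ref{lem:layers} and Claim~\ref{cl:walk},
\[
\ed(w,L)\le c+(2D+2\Delta)u+u=c+Pu.\qedhere
\]
\end{proof}

Each block has a constant number of options, so Theorem~\ref{thm:bs} follows.

\section{Hardness for four letters}\label{sec:four}

We prove Theorem~\ref{thm:alphabet} by reducing the number of generators first to three and then to two. Both reductions use the same conjugation step, applied to different gadgets.

\subsection{The conjugation step}

Let $w$ be a string, and let $X$ be obtained by replacing each letter of $w$ with a \emph{gadget} of at most five letters. A \emph{cell} is a union $J=I\cup I'$ of two intervals of positions of $w$, with $I$ before $I'$ and $I'$ possibly empty. Consider a matching on the gadgets of $J$ in which every arc joins a positive letter to a negative letter. Call an arc \emph{long} if it joins a gadget of $I$ to a gadget of $I'$.

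The matching is \emph{pure} if it is a folding. It is \emph{shifted} if all arcs that are not long join inverse letters, and there are generators $x\ne y$ such that every long arc has generator $x$ at its left end and $y$ at its right end.

\begin{definition}
Let $\kappa\in\{0,2\}$. The gadgets are \emph{$\kappa$-stiff} if, for every cell $J$, every pure matching leaves at least $\kappa|J|+\|w[J]\|$ positions unmatched, and every shifted matching leaves at least $\kappa|J|+\|w[J]\|-4$ positions unmatched.
\end{definition}

Let $F$ be a free group on new generators. Assign to each generator $x$ of $X$ a word $\gamma_x$ over them such that
\begin{equation}\label{eq:sidon}
\text{the elements }\gamma_x\gamma_y^{-1}\in F,\text{ for ordered pairs }x\ne y,\text{ are distinct and different from }1.
\end{equation}
With one more generator $t$, form $Y$ from $X$ by the substitutions
\[
x\mapsto\gamma_x\,t\,\gamma_x^{-1},\qquad \bar x\mapsto\gamma_x\,\bar t\,\gamma_x^{-1}.
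\]
Give $t$ weight $1$ and the generators of $F$ weight $250$. We identify the occurrences of $t$ and $\bar t$ with the positions of $X$.

\begin{lemma}\label{lem:conj}
Every folding of $X$ extends to a folding of $Y$ that matches all letters of $F$. If the gadgets are $\kappa$-stiff, then $\|Y\|_{\wt}\ge\kappa|w|+\|w\|$.
\end{lemma}

\begin{proof}
For the first statement, match the images of paired positions by parallel arcs. At an unmatched position, fold $\gamma_x$ onto $\gamma_x^{-1}$.

For the second, take a folding of $Y$ that leaves $f$ letters of $F$ and $u$ positions of $X$ unmatched. \emph{Mark} each position of $X$ whose image contains an unmatched letter of $F$. The unmarked positions form at most $f+1$ intervals, called \emph{pieces}.

The \emph{height} of a position of $X$ is the product in $F$ of the matched $F$-letters that precede its $t$ or $\bar t$. The two ends of an arc have equal heights, since the matched $F$-letters under the arc cancel. In a piece $s$, a position with generator $x$ has height $\delta_s\gamma_x$, where $\delta_s$ depends only on $s$. An arc from generator $x$ in piece $s$ to generator $y$ in piece $s'$ therefore satisfies
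\begin{equation}\label{eq:height}
\gamma_x\gamma_y^{-1}=\delta_s^{-1}\delta_{s'}.
\end{equation}
By~\eqref{eq:sidon}, arcs within one piece join inverse letters. If $f=0$, the matching of $X$ is pure and we are done. Assume $f\ge1$.

A \emph{bundle} is the nonempty set of all arcs between two distinct pieces. The pieces and bundles form an outerplanar graph, so there are at most $2(f+1)\le4f$ bundles. For each bundle take two intervals, one spanned by its left ends and one by its right ends. The arcs of a bundle are nested. Any arc with an end in one of these intervals is trapped between the outermost and innermost of them, so it has both ends in their union. In particular, the intervals of different bundles are disjoint.

The remaining unmarked positions form at most $(f+1)+8f\le10f$ maximal intervals. An arc from such an interval either stays in it or ends at a marked position. Indeed, an arc to an unmarked position stays in the same piece, and it can neither enter nor pass over an interval of a bundle.

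We now have at most $18f$ intervals. Discard every gadget that is not contained in one of them. At most $19f$ gadgets are discarded. Removing their arcs creates at most $95f$ new unmatched positions in the other gadgets. Those gadgets fall into at most $14f$ pairwise non-crossing cells, one for each bundle and one for each remaining interval. All remaining arcs stay within cells. By~\eqref{eq:sidon} and~\eqref{eq:height}, the matching in each cell is pure or shifted. Stiffness and Fact~\ref{fact:sub} give
\[
u+95f\ \ge\ \sum_J\bigl(\kappa|J|+\|w[J]\|-4\bigr)\ \ge\ \kappa(|w|-19f)+(\|w\|-19f)-56f .
\]
Hence $u+208f\ge\kappa|w|+\|w\|$, and the unmatched weight is $u+250f$.
\end{proof}

\subsection{Reducing any alphabet to six letters}

\begin{lemma}\label{lem:six}
Given $w$ of length $n$, one can compute in $O(n\log n)$ time a string $V$ over three generators $t,g,h$ with $\|V\|=2n+\|w\|$. Moreover, some optimal folding of $V$ matches all letters with generator $g$ or $h$.
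\end{lemma}

\begin{proof}
Take three copies $x_1,x_2,x_3$ of each generator $x$ of $w$, and a fresh generator $z_i$ for each position $i$. The gadget for position $i$ is
\[
z_i\,x_1x_2x_3\,\bar z_i\quad\text{if }w_i=x,\qquad\qquad z_i\,\bar x_3\bar x_2\bar x_1\,\bar z_i\quad\text{if }w_i=\bar x .
\]
Given a folding of $w$, replace every arc by three parallel arcs, and join $z_i$ to $\bar z_i$ at every unmatched position. An optimal folding of $w$ thus gives a folding of $X$ with $2n+\|w\|$ unmatched positions.

We show that the gadgets are $2$-stiff. In a shifted matching whose long arcs involve some $z_i$, there are at most two long arcs. Removing them creates at most four unmatched positions and leaves a pure matching. In every other case, the long arcs that join non-inverse letters involve at most two of the copy indices $1,2,3$. Choose an index $k$ that they avoid. Then the arcs at copies with index $k$ form a folding of $w[J]$, and each $z_i$ can only be matched to $\bar z_i$.

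If $z_i$ is matched, its gadget has three unmatched letters. Otherwise it has at least two, and at least three if its $k$-th copy is unmatched. Summing over the cell gives at least $2|J|+\|w[J]\|$.

Give the $O(n)$ generators of $X$ distinct codes $\beta_x\in\{g,h\}^\ell$, with $\ell=O(\log n)$, and set $\gamma_x=\beta_x\beta_x$. For $x\ne y$, fewer than $\ell$ letters cancel from each side of $\gamma_x\gamma_y^{-1}$. The reduced word begins with $\beta_x$ and ends with $\beta_y^{-1}$, so~\eqref{eq:sidon} holds. Apply Lemma~\ref{lem:conj}, and remove the weights by Lemma~\ref{lem:weights}. The folding constructed above extends to an optimal one that matches all $g$- and $h$-letters.
\end{proof}

\subsection{Reducing six letters to four}

\begin{lemma}\label{lem:four}
Let $V$ be a string over $t,g,h$ with an optimal folding that matches all $g$- and $h$-letters. One can compute in linear time a string $V'$ over two generators with $\|V'\|=\|V\|$.
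\end{lemma}

\begin{proof}
Use the gadgets $t\mapsto t_0$, $g\mapsto g_1g_2g_3$ and $h\mapsto h_1h_2h_3$, and their inverse words for the negative letters. The given optimal folding yields a folding of the resulting string $X$ with $\|V\|$ unmatched positions.

We show that these gadgets are $0$-stiff. In a cell $J=I\cup I'$, the letters with generators $t_0,g_k,h_k$ form a copy of $V[J]$. Call it \emph{projection $k$}. A pure matching restricts to a folding of projection $1$. A shifted matching whose long arcs do not involve $t_0$ avoids some projection with these arcs, and restricts to a folding of it. In both cases at least $\|V[J]\|$ positions are unmatched.

By symmetry, it remains to treat long arcs that join $g_1$ in $I$ to $t_0$ in $I'$. Let $\sigma$ be the number of positive minus the number of negative letters at their right ends. Remove the long arcs. No remaining arc encloses any of these right ends. Repeatedly pairing consecutive ones of opposite signs therefore matches all but $|\sigma|$ of them, without crossings. This gives a folding of projection $3$. If that projection originally had $u$ unmatched positions, then $\|V[J]\|\le u+|\sigma|$.

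The signed counts of $g_1$ and $g_2$ in the gadgets of $I$ are equal. Arcs within $I$ contribute zero to both counts. The long arcs contribute $-\sigma$ to the first and zero to the second. So at least $|\sigma|$ letters with generator $g_1$ or $g_2$ were unmatched. None of them is in projection $3$, which proves stiffness.

Number the seven generators of $X$ by $j=0,\dots,6$. Let $F$ have a single generator $c$, and put $\gamma_j=c^{2^j}$. The differences $2^i-2^j$ for $i\ne j$ are distinct and nonzero, so~\eqref{eq:sidon} holds. Lemmas~\ref{lem:conj} and~\ref{lem:weights} give the required string.
\end{proof}

Lemmas~\ref{lem:six} and~\ref{lem:four} prove Theorem~\ref{thm:alphabet}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $L(G)\ne\{\eps\}$, apply Theorem~\ref{thm:bs}, and then apply Lemma~\ref{lem:select} and Theorem~\ref{thm:alphabet} to each instance. In Theorem~\ref{thm:alphabet}, the numbers of arcs in optimal foldings of the input and output differ by an integer determined by their lengths. We absorb it into $N_j$. If $\eps\in L(G)$, add an instance with $X_j=\eps$ and $N_j=n$.
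\end{proof}

\section{Dyck edit distance and the equivalence}

Theorem~\ref{thm:main} covers Dyck edit distance with a fixed number of bracket types. A direct reduction handles an unrestricted number.

\begin{lemma}\label{lem:dyck}
Dyck edit distance reduces in linear time to Bracket Selection with $P=2$ and costs in $\{0,1\}$.
\end{lemma}

\begin{proof}
An insertion can be replaced by deleting the partner of the inserted bracket. So the distance is the least cost of a matching of the input, where an unmatched position costs $1$ and an arc costs the number of substitutions it needs. An arc costs $0$ if it is a correct pair, $2$ if it joins a closing bracket to a later opening bracket, and $1$ otherwise. Arcs of cost $2$ may be omitted.

Make a block for each position, offering its own bracket at cost $0$. Add two new types, whose brackets cost $1$ each. The first can be opened by any opening input bracket and closed by any input bracket. The second can be opened by any input bracket and closed by any closing input bracket. These types realize every arc of cost $1$ at total cost $2$, and realize no arc of cost $2$. With $P=2$, the value is twice the distance.
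\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
Problem 2 reduces to Problem 1 by Theorem~\ref{thm:alphabet}, and contains it as a special case. Problem 5 reduces to Problem 1 by Theorem~\ref{thm:main}. Problem 4 reduces to Problem 2 by Lemmas~\ref{lem:dyck} and~\ref{lem:select}. Chang \cite{Cha19} proved that RNA folding over four letters reduces, in linear time, to Dyck edit distance over ten symbols. This reduces Problem 1 to Problem 3, which is a special case of both Problem 4 and Problem 5. All these reductions run in $\tilde O(n)$ time and produce a constant number of instances.
\end{proof}

\end{document}
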